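\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\bbR{\mathbb R}
\newcommand\bbZ{\mathbb Z}
\newcommand\bbC{\mathbb C}
\newcommand\dd{\,\mathrm d}
\newcommand\ii{\mathrm i}
\newcommand\eps{\varepsilon}
\newcommand\eqd{\overset{\mathrm d}{=}}
\newcommand\Bex{\mathcal B_{\mathrm{ex}}}
\newcommand\Bsn{\mathcal B_{\mathrm{sn}}}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cS{\mathcal S}
\newcommand\mun{\mu^{(n)}}
\newcommand\hmun{\hat\mu^{(n)}}
\newcommand\Wmin{W_{\min}}

\begin{document}

\title[Brownian areas, ISE and lattice trees]
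{Brownian areas, self-intersections of ISE\\ and the number of lattice trees}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the self-intersection local time of the integrated
super-Brownian excursion (ISE) is distributed as a Brownian area. In the
plane it is a multiple of the Brownian excursion area. In three
dimensions it is a multiple of the Brownian snake area, that is, of the
mean distance to a typical point of the Brownian sphere. We determine
the law of the snake area: its double Laplace transform is given by the
ground state of the imaginary cubic oscillator.

We then count spread-out lattice trees in $\bbZ^2$ and $\bbZ^3$. As the
range tends to infinity, we obtain the crossover function, the first
correction to the growth constant $\tau$, and the Parisi--Sourlas laws
$\tau^n/n$ and $\tau^n/n^{3/2}$. These laws are proved for sizes $n$
between the crossover size and a fixed higher power of it.
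\end{abstract}

\maketitle

\section{Introduction}\label{Sintro}

Write $e(t)$, $0\le t\le1$, for a normalized Brownian excursion and
$\Bex:=\int_0^1e(t)\dd t$ for its area. The law of $\Bex$ is known in
detail. Its Laplace transform is
\begin{equation}\label{airy}
\E e^{-t\Bex}=\sqrt{2\pi}\,t\sum_{j\ge1}\exp\bigl(-2^{-1/3}|a_j|t^{2/3}\bigr),
\qquad t>0,
\end{equation}
where $0>a_1>a_2>\dots$ are the zeros of the Airy function; see Louchard
\cite{Lou} and the survey \cite{Jsurvey}. Tak\'acs \cite{Tak} gave a
recursion for the moments, and Janson and Louchard \cite{JL} expanded
the right tail.

The excursion codes the continuum random tree, with the distance
\[
\Delta(s,t):=2\Bigl(e(s)+e(t)-2\min_{[s,t]}e\Bigr),\qquad s\le t,
\]
and $2\Bex$ is the mean distance to its root. Given $e$, let $W(t)$,
$0\le t\le1$, be the continuous centred Gaussian process in $\bbR^d$
with $W(0)=0$ and independent coordinates, each with increments of
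variance $\Delta(s,t)$. This is the head of the Brownian snake. Its
occupation measure $\mu$ is the \emph{integrated super-Brownian
excursion} (ISE) of Aldous \cite{AldISE}. For $d\le3$, $\mu$ has a
square integrable density $f_d$, and we define the self-intersection
local time by
\[
I_d:=\frac12\int_{\bbR^d}f_d(x)^2\dd x .
\]
For $d=1$ we also define the \emph{Brownian snake area}
\[
\Bsn:=\int_0^1\bigl(W(t)-\Wmin\bigr)\dd t,\qquad \Wmin:=\min_tW(t).
\]
Up to a constant factor, $W-\Wmin$ is the distance to a typical point of
the Brownian sphere, the scaling limit of random planar maps
\cite{CS,LGgeo}. Thus $\Bsn$ is the analogue of $\Bex$ for random
surfaces. Our first result is the following.

\begin{theorem}\label{Tid}
\[
I_2\eqd\frac1{2\pi}\Bex
\qquad\text{and}\qquad
I_3\eqd\frac1{12\pi}\Bsn .
\]
\end{theorem}

For example, \cite[Theorem 1.1]{JL} now gives
$\P(I_2>x)\sim12\sqrt{6\pi}\,xe^{-24\pi^2x^2}$ as $x\to\infty$.

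To describe the law of $\Bsn$, consider the imaginary cubic oscillator
\begin{equation}\label{osc}
-\frac{\mathrm d^2}{\mathrm dy^2}+\ii(y^3+\alpha y)\qquad\text{on }L^2(\bbR).
\end{equation}
For large $\alpha>0$ it has exactly one eigenvalue of the form
$\cE(\alpha)=2(\alpha/3)^{3/2}+(1+o(1))(3\alpha)^{1/4}$, the ground
state; see Section~\ref{Sosc}. Let $(\alpha_*,\infty)$ be the largest
interval along which $\cE$ continues analytically.

\begin{theorem}\label{Tsn}
Let $\psi(t):=\E e^{-t\Bsn}$. We have $-\infty<\alpha_*<0$ and
\begin{equation}\label{double}
\int_0^\infty e^{-sm}\psi\bigl(m^{5/4}\bigr)\frac{\dd m}{\sqrt{2\pi m}}
=6^{2/5}\cE''\bigl(6^{-1/5}s\bigr),\qquad s>6^{1/5}\alpha_* .
\end{equation}
The singularity of $\cE$ at $\alpha_*$ is a square root, and for some
constant $A>0$,
\begin{equation}\label{psias}
\psi(t)\sim A\,t^{4/5}\exp\bigl(-6^{1/5}|\alpha_*|t^{4/5}\bigr),
\qquad t\to\infty .
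\end{equation}
\end{theorem}

Numerical work on \eqref{osc} gives $\alpha_*\approx-2.61$, see
\cite{DT}; we do not use this value. The two terms of
$\Bsn=\int W-\Wmin$ have been studied separately, the first by Janson
and Chassaing \cite{JC} and the second by Delmas \cite{Del}. We know of
no earlier formula for the law of their difference.

We apply these results to a counting problem. Join two distinct points
$x,y\in\bbZ^d$ if $\|x-y\|_\infty\le L$, and put $D:=(2L+1)^d$. A
\emph{lattice tree} is a finite subtree of this graph. Let $t_n$ be the
number of lattice trees with $n$ vertices, up to translation, and let
$\tau:=\lim t_n^{1/n}$ be the growth constant. Parisi and Sourlas
\cite{PS} predicted that $t_n$ is asymptotic to a constant times
$\tau^nn^{-\theta}$, with $\theta=1$ for $d=2$ and $\theta=3/2$ for
$d=3$.

\begin{theorem}\label{T2}
Let $d=2$. There is $\delta>0$ such that, as $L\to\infty$, uniformly for
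$1\le n\le D^{2/3+\delta}$,
\begin{equation}\label{cross2}
t_n\sim\frac{n^{n-2}}{n!}D^{n-1}\,
\E\exp\Bigl(-\frac{6n^{3/2}}{\pi D}\Bex\Bigr).
\end{equation}
If in addition $n/D^{2/3}\to\infty$, then
\begin{equation}\label{ps2}
t_n\sim\frac6{\pi D^2}\cdot\frac{\tau^n}n .
\end{equation}
The growth constant satisfies
\[
\ln\tau=1+\ln D-\Bigl(\frac{18}{\pi^2}\Bigr)^{1/3}|a_1|\,D^{-2/3}
+O\bigl(D^{-2/3-\delta}\bigr).
\]
\end{theorem}

\begin{theorem}\label{T3}
Let $d=3$. There is $\delta>0$ such that, as $L\to\infty$, uniformly for
$1\le n\le D^{4/5+\delta}$,
\begin{equation}\label{cross3}
t_n\sim\frac{n^{n-2}}{n!}D^{n-1}\,
\E\exp\Bigl(-\frac{\sqrt{12}\,n^{5/4}}{\pi D}\Bsn\Bigr).
\end{equation}
If in addition $n/D^{4/5}\to\infty$, then, with $A$ as in \eqref{psias},
\begin{equation}\label{ps3}
t_n\sim\frac{(12/\pi^2)^{2/5}A}{\sqrt{2\pi}\,D^{9/5}}\cdot\frac{\tau^n}{n^{3/2}} .
\end{equation}
The growth constant satisfies
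\[
\ln\tau=1+\ln D-\Bigl(\frac{864}{\pi^4}\Bigr)^{1/5}|\alpha_*|\,D^{-4/5}
+O\bigl(D^{-4/5-\delta}\bigr).
\]
\end{theorem}

Brydges and Imbrie \cite{BI} proved the Parisi--Sourlas exponents for
branched polymers of hard spheres in the continuum; see also Kenyon and
Winkler \cite{KW}. Their proof uses an exact supersymmetry, which
lattice trees do not have. The closest precursors of Theorem~\ref{T2},
and of the first identity in Theorem~\ref{Tid}, are due to Cardy
\cite{Car1,Car2} and Imbrie \cite{Imb}. They found an Airy crossover
function for supersymmetric planar polymers with weak repulsion.

For lattice trees in low dimensions much less is known. Madras
\cite{Mad} proved $t_n\le C\tau^nn^{-(d-1)/d}$ for nearest neighbour
trees, and Penrose \cite{Pen} proved $\tau\sim eD$ in the spread-out
limit. For $d>8$ and large $L$, Hara and Slade \cite{HS} proved
$\theta=5/2$, and the relative correction to $eD$ is of order $D^{-1}$
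\cite{KS}. To our knowledge, \eqref{ps2} and \eqref{ps3} are the first
asymptotic formulas with the Parisi--Sourlas exponents for undirected
lattice trees.

\begin{remark}
We do not prove the full Parisi--Sourlas prediction, in which $L$ is
fixed and $n\to\infty$. Our exponent $\delta$ is small, and we have not
tried to optimize it.
\end{remark}

The proof of Theorem~\ref{Tid} is by moments. Section~\ref{Smom} writes
the moments of $I_d$ as sums over cubic graphs in which only $d-2$
appears. For $d=2$ this leads to Tak\'acs' recursion, and for $d=3$ to
the perturbation series of the cubic oscillator. Sections~\ref{SP}
and~\ref{Sosc} arrive at the same oscillator from $\Bsn$, through the
first Painlev\'e equation, and Section~\ref{Sasym} analyses the
singularity. Lattice trees are linked to ISE by a comparison theorem,
which is stated in Section~\ref{Scomp} and proved in
Section~\ref{Sproof}.

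The letters $C$ and $c$ stand for positive constants that may change
from line to line. We write $\|X\|_k:=(\E|X|^k)^{1/k}$.

\section{Subtrees spanned by random points}\label{Strees}

Let $d\in\{2,3\}$. A \emph{shape} is a tree with $r\ge2$ labelled leaves
whose other vertices have degree 3. It has $2r-3$ edges, and there are
$(2r-5)!!\le(2r)^r$ shapes. Take $r$ independent uniform points of the
continuum random tree. By Aldous \cite{AldCRT}, the subtree that they
span has a given shape and edge lengths $\ell=(\ell_e)$ with density
\begin{equation}\label{crt}
|\ell|\,e^{-|\ell|^2/2},\qquad|\ell|:=\textstyle\sum_e\ell_e .
\end{equation}
Given this subtree, the increments of $W$ along its edges are
independent, with densities $p_{\ell_e}$, where
$p_t(x):=(2\pi t)^{-d/2}e^{-|x|^2/2t}$.

For the discrete counterpart, let $T$ be a uniform tree on
$\{1,\dots,n\}$. Give the vertices positions $S_i\in\bbZ^d$ whose
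increments along the edges, the \emph{steps}, are independent and
uniform on $\{-L,\dots,L\}^d$. Each lattice tree has $n!$ labellings, so
\begin{equation}\label{tn}
t_n=\frac{n^{n-2}}{n!}D^{n-1}\,\P(S\text{ is injective}).
\end{equation}
Put $M:=2L+1$, $h:=\sqrt{12}/(Mn^{1/4})$ and
$\mun:=n^{-1}\sum_i\delta_{hS_i}$.

Take $r$ independent uniform vertices of $T$. The marked subtree that
they span can be described by a shape and integer lengths $\ell_e\ge0$.
It has $s=1+|\ell|$ vertices. The description is unique if all
$\ell_e\ge1$; otherwise we fix one. A given labelled tree with $s$
vertices is contained in $T$ with probability $sn^{1-s}$, and a tree
whose leaves are all marked has no nontrivial automorphism. Hence a
given description has probability at most
\begin{equation}\label{q}
q(s):=s\,n^{1-r}\prod_{j=0}^{s-1}\Bigl(1-\frac jn\Bigr),
\end{equation}
with equality if all $\ell_e\ge1$.

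\begin{lemma}\label{LF}
For integers $k\ge2$ and $\xi\in\bbR^d$,
\[
\bigl\||\hat\mu(\xi)|^2\bigr\|_k\le Ck(1+|\xi|)^{-4}.
\]
If $2k\le n$ and $\|h\xi\|_\infty\le\pi$, then
\[
\bigl\||\hmun(\xi)|^2\bigr\|_k\le Ck\bigl((1+|\xi|)^{-4}+n^{-1}\bigr).
\]
\end{lemma}

\begin{proof}
Let $r=2k$. Then $\E|\hat\mu(\xi)|^r$ is the characteristic function of
a signed sum of the positions of $r$ uniform points, with $k$ signs of
each kind. Given the spanned subtree, this is a product over the edges.
Each of the $r$ edges at a leaf contributes $e^{-\ell_e|\xi|^2/2}$, and
each of the other $r-3$ edges contributes at most 1. The density
\eqref{crt} is at most $Ce^{r-\sqrt r|\ell|}$. Thus
\[
\E|\hat\mu(\xi)|^r\le C(2r)^re^r\,r^{-(r-3)/2}\bigl(2|\xi|^{-2}\bigr)^r
\le\bigl(C\sqrt r\,|\xi|^{-2}\bigr)^r .
\]
In the discrete case, $q(s)\le Cn^{3/2-r}e^{r-\sqrt{r/n}\,|\ell|}$. Let
$\varphi$ be the characteristic function of a step. Summing over
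$\ell_e$ gives at most $(1-|\varphi(h\xi)|)^{-1}$ for an edge at a leaf,
and at most $2\sqrt{n/r}$ for any other edge. Hence
\[
\|\hmun(\xi)\|_r\le C\sqrt{r/n}\,\bigl(1-|\varphi(h\xi)|\bigr)^{-1}.
\]
Since $\varphi$ is a product of normalized Dirichlet kernels,
$1-|\varphi(h\xi)|\ge c\min(1,M^2h^2|\xi|^2)$, and $M^2h^2=12n^{-1/2}$.
For $|\xi|\le1$ we use the trivial bound 1 in both cases.
\end{proof}

For a finite measure $\nu$ on $\bbR^d$ and $\eps>0$, let
\[
I^\eps(\nu):=\frac12\iint p_\eps(x-y)\,\nu(\mathrm dx)\nu(\mathrm dy)
=\frac1{2(2\pi)^d}\int|\hat\nu(\xi)|^2e^{-\eps|\xi|^2/2}\dd\xi .
\]
Lemma~\ref{LF} shows that $\hat\mu\in L^2$ almost surely. Thus $f_d$
exists and $I^\eps(\mu)\uparrow I_d$ as $\eps\downarrow0$. By
Minkowski's inequality and $1-e^{-y}\le y^{1/4}$,
\begin{equation}\label{Ik}
\|I_d\|_k\le Ck,\qquad\|I_d-I^\eps(\mu)\|_k\le Ck\eps^{1/4}.
\end{equation}
In particular, the law of $I_d$ is determined by its moments.

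\section{A comparison theorem}\label{Scomp}

Define the crossover size $n_0$ and the coupling $\beta$ by
\[
n_0:=D^{4/(8-d)},\qquad\beta:=n^2h^d=12^{d/2}(n/n_0)^{2-d/4}.
\]

\begin{theorem}\label{Tcomp}
Let $d\in\{2,3\}$. There is $\delta_0>0$ such that, as $L\to\infty$,
uniformly for $1\le n\le n_0^{1+\delta_0}$,
\[
\P(S\text{ is injective})\sim\E e^{-\beta I_d}.
\]
\end{theorem}

At the top of this range both sides are exponentially small in a power
of $L$, so convergence in distribution would not be enough. The proof is
in Section~\ref{Sproof}. Here we deduce the counting results from it and
from Theorems~\ref{Tid} and~\ref{Tsn}.

\begin{proof}[Proof of Theorems \ref{T2} and \ref{T3}]
Formulas \eqref{cross2} and \eqref{cross3} follow from \eqref{tn} and
Theorems~\ref{Tcomp} and~\ref{Tid}. Put
\[
\gamma_2:=(18/\pi^2)^{1/3}|a_1|,\qquad
\gamma_3:=(864/\pi^4)^{1/5}|\alpha_*|,\qquad
\tau_0:=eD\,e^{-\gamma_d/n_0},
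\]
and $n_1:=\lfloor n_0^{1+\delta_0}\rfloor$. By Stirling's formula,
\eqref{airy} and \eqref{psias}, formulas \eqref{ps2} and \eqref{ps3}
hold with $\tau_0$ in place of $\tau$ when $n\le n_1$ and
$n/n_0\to\infty$. The same estimates give, for large $L$,
\begin{equation}\label{tj}
t_j\le C\tau_0^j\quad(j\le n_1),\qquad t_{n_1}\ge D^{-C}\tau_0^{n_1}.
\end{equation}
All remaining claims follow, with $\delta=\delta_0/2$, once we show that
\begin{equation}\label{tau}
|\ln\tau-\ln\tau_0|\le C(\ln D)/n_1 .
\end{equation}

The usual concatenation in lexicographic order gives
$t_{i+j}\ge t_it_j$. Hence $\tau\ge t_{n_1}^{1/n_1}$, which is the lower
bound in \eqref{tau}.

For the upper bound, let $k:=\lfloor n_1/2\rfloor$ and root a lattice
tree with $n$ vertices. While more than $k$ edges remain, choose a
vertex, as far from the root as possible, that has at least $k$ edges
below it. Each branch at this vertex has at most $k$ edges, so we can
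remove a union of branches with between $k$ and $2k-1$ edges. This
partitions the edges into $r\le n/k+1$ subtrees with at most $n_1$
vertices each, and with $n+r-1$ vertices in total. The pieces form a
rooted plane tree, for which there are at most $4^r$ choices. To recover
the lattice tree we need, for each piece, its size, its translation
class, its root, and the vertex of its parent to which it is attached.
Therefore, by \eqref{tj},
\[
t_n\le\tau_0^n\sum_{r\le n/k+1}\bigl(Cn_1^3\tau_0\bigr)^r .
\]
Taking $n$th roots and letting $n\to\infty$ completes the proof of
\eqref{tau}.
\end{proof}

\section{Moments of the self-intersection local time}\label{Smom}

For $k\ge2$, let $\cG_k$ be the set of isomorphism classes of connected
cubic multigraphs with $k$ independent cycles. They have $2k-2$ vertices
and $3k-3$ edges. Automorphisms are understood to act on half-edges. For
$G\in\cG_k$ with edge lengths $\ell$, let
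\[
U_G(\ell):=\sum_{T'}\prod_{e\notin T'}\ell_e ,
\]
where $T'$ runs over the spanning trees of $G$. The cancellation in the
next lemma is the diagrammatic form of the dimensional reduction of
\cite{PS}.

\begin{lemma}\label{Lmom}
We have
$\E I_d=\frac12(2\pi)^{-d/2}\int_0^\infty y^{1-d/2}e^{-y^2/2}\dd y$, and
for $k\ge2$,
\begin{equation}\label{mom}
\E I_d^k=\frac{k!}{(2\pi)^{kd/2}}\sum_{G\in\cG_k}\frac1{|\Aut G|}
\int U_G(\ell)^{1-d/2}\,|\ell|\,e^{-|\ell|^2/2}\dd\ell .
\end{equation}
\end{lemma}

\begin{proof}
Take $2k$ uniform points, and let $Z_j$ be the increment of $W$ from
point $2j-1$ to point $2j$. Given the spanned subtree, let $\Sigma$ be
the covariance matrix of the first coordinates of $Z_1,\dots,Z_k$. Then
\[
\E I^\eps(\mu)^k=2^{-k}\E\prod_jp_\eps(Z_j)
=2^{-k}(2\pi)^{-kd/2}\E\det(\Sigma+\eps)^{-d/2}.
\]
We let $\eps\downarrow0$ by monotone convergence. For $k=1$, the claim
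follows from \eqref{crt}.

For $k\ge2$, glue leaf $2j-1$ to leaf $2j$ for each $j$, and merge the
two edges that meet there. We obtain a graph $G\in\cG_k$ with a spanning
tree $T'$, whose $k$ remaining edges are ordered and oriented. This is a
bijection between shapes and isomorphism classes of such decorated
graphs, and $\Aut G$ acts freely on the decorations. The matrix $\Sigma$
is the Gram matrix of the fundamental cycles of $T'$, so
$\det\Sigma=U_G(\ell)$ by Kirchhoff's theorem.

For given $G$ and $T'$ there are $2^kk!$ decorations. Integrating over
the positions of the gluing points gives the factor
$\prod_{e\notin T'}\ell_e$. The sum of this factor over $T'$ is
$U_G(\ell)$, and \eqref{mom} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tid} for $d=2$]
Let $\omega_k$ be the sum of $1/|\Aut G|$ over connected multigraphs
with $k$ independent cycles, one vertex of degree 1 and all others of
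degree 3. Then $\omega_1=1/2$. For $k\ge2$ such a graph arises by
attaching a pendant edge to the middle of an edge of a graph in $\cG_k$,
so $\omega_k=(3k-3)\sum_{\cG_k}|\Aut G|^{-1}$. For $d=2$ the integral in
\eqref{mom} equals $\int_0^\infty y^{3k-3}e^{-y^2/2}\dd y/(3k-4)!$. By
the duplication formula,
\begin{equation}\label{tak}
\E(2\pi I_2)^k=\frac{4\sqrt\pi\,2^{-k/2}k!}{\Gamma((3k-1)/2)}K_k,
\qquad K_k:=2^{-k-1}\omega_k .
\end{equation}
This holds also for $k=1$.

Let $k\ge2$, and delete the pendant edge and its two endpoints. Two
unordered loose ends remain. They lie either in different components, or
in one component with $k-1$ cycles. In the second case, one end can be
regarded as attached to one of the $3k-4$ edges of a graph counted by
$\omega_{k-1}$. Hence
$\omega_k=\frac12(3k-4)\omega_{k-1}+\frac12\sum_{j=1}^{k-1}\omega_j\omega_{k-j}$,
that is,
\begin{equation}\label{rec}
K_1=\frac18,\qquad K_k=\frac{3k-4}4K_{k-1}+\sum_{j=1}^{k-1}K_jK_{k-j}.
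\end{equation}
By Tak\'acs \cite{Tak}, see also \cite[Section 9]{JL}, $\E\Bex^k$ is
given by the expression in \eqref{tak} with $K_k$ defined by
\eqref{rec}. Thus all moments agree.
\end{proof}

For $d=3$, put $\nu_k:=(5k-6)/4$ and
\begin{equation}\label{Ak}
A_k:=\sum_{G\in\cG_k}\frac1{|\Aut G|}
\int(2\pi)^{-k/2}U_G(\ell)^{-1/2}e^{-|\ell|}\dd\ell .
\end{equation}
The measure $U_G(\ell)^{-1/2}\dd\ell$ is homogeneous of degree $2\nu_k$.
Comparing the radial integrals in \eqref{mom} and \eqref{Ak}, we find
\begin{equation}\label{mom3}
\E(2\pi I_3)^k=\frac{\sqrt{2\pi}\,k!}{2^{\nu_k}\Gamma(\nu_k)}A_k\quad(k\ge2),
\qquad
\E(12\pi I_3)=\frac{3\cdot2^{-3/4}\sqrt\pi}{\Gamma(3/4)} .
\end{equation}

\section{The snake area and the first Painlev\'e equation}\label{SP}

In this section $W$ is one-dimensional. The variable $\max|W|$ has
finite moments of all orders \cite{Del}. For $x,m>0$, a snake of mass
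$m$ started at $x$ has head $x+m^{1/4}W$. Let
$\cS:=\{x+m^{1/4}\Wmin>0\}$ be the event that it stays positive, and let
\begin{equation}\label{Y}
Y:=m\int_0^1\bigl(x+m^{1/4}W(t)\bigr)\dd t
=m\bigl(x+m^{1/4}\Wmin\bigr)+m^{5/4}\Bsn .
\end{equation}
Define
\begin{equation}\label{u}
u(x)=u(x;s,g):=\int_0^\infty\E\bigl(1-\mathbf 1_{\cS}\,e^{-sm-gY}\bigr)
\frac{\dd m}{\sqrt{2\pi m^3}} .
\end{equation}
We use the following known facts. For $s,g\ge0$, the function $u$ is
finite on $(0,\infty)$ and
\begin{equation}\label{PI}
u''=u^2-2(s+gx).
\end{equation}
This is the equation for the Laplace functional of the occupation
measure with infinite boundary value; see Dynkin \cite{Dyn} and Le Gall
\cite[Chapters V and VI]{LG}. (The potential $s+gx$ is an increasing
limit of bounded ones. The excursion measure and the spatial variance in
\cite{LG} are both half of ours.) Moreover, see \cite{Del},
\begin{equation}\label{u0}
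u(x;0,0)=\frac6{x^2},\qquad
u(x;s,0)=\sqrt{2s}\Bigl(1+\frac3{\sinh^2((s/2)^{1/4}x)}\Bigr).
\end{equation}

Let $\Psi(s)$ be the integral in \eqref{double}, and let
$s_*\in[-\infty,0]$ be its abscissa of convergence. By \eqref{Y},
$Y\ge m^{5/4}\Bsn$ on $\cS$. Hence, for $g=1$, \eqref{u} defines an
analytic function of $s$ in $\Re s>s_*$, and uniformly in $x$,
\begin{equation}\label{bdd}
|\partial_su|\le\Psi(\Re s),\qquad|\partial_s^2u|\le|\Psi'(\Re s)| .
\end{equation}
Equation \eqref{PI}, written in integrated form, extends to these $s$ by
analytic continuation. A change of variable in \eqref{u} gives
\begin{equation}\label{scale}
u(x;s,g)=a^2u(ax;a^{-4}s,a^{-5}g),\qquad a>0,
\end{equation}
so we may also allow any $g>0$ and $s>g^{4/5}s_*$.

Up to scaling, \eqref{PI} is the first Painlev\'e equation, all of whose
solutions are meromorphic in $\bbC$ \cite{GLS}. Since $u(x)\to\infty$ as
$x\downarrow0$, the point $0$ is a pole. Substitution in \eqref{PI}
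gives
\begin{equation}\label{laurent}
u(x)=\frac6{x^2}+\frac s5x^2+\frac g3x^3-\frac F{42}x^4+\dotsb,
\end{equation}
where $F=F(s,g)$ is the one coefficient that the equation leaves free.
The later coefficients are polynomials in $(s,g,F)$. For bounded values
of these three parameters, the series converges uniformly in a fixed
punctured disc.

Let $H:=\frac12(u')^2-\frac13u^3+2(s+gx)u$. Then $H'=2gu$ by \eqref{PI},
and $H(x)=-12g/x+2F+o(1)$ as $x\downarrow0$ by \eqref{laurent}. Hence,
for every $X>0$,
\begin{equation}\label{FH}
2F=H(X)+\frac{12g}X+2g\int_0^X\Bigl(\frac6{x^2}-u(x)\Bigr)\dd x .
\end{equation}
By \eqref{PI}, $u'(X)$ can be expressed through the values of $u$ on
$[X,2X]$. Thus \eqref{FH} shows that $F$ depends on the parameters as
smoothly as $u$ does. In particular, $F(s):=F(s,1)$ is analytic on
$(s_*,\infty)$.

\begin{lemma}\label{LF2}
Let $g=1$, $s>s_*$ and $v:=\partial_su\ge0$. Then
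\[
F''(s)=\Psi(s)=\int_0^\infty v(x)^3\dd x .
\]
\end{lemma}

\begin{proof}
Let $w:=-\partial_s^2u\ge0$. By \eqref{Y},
$\int_0^\infty\mathbf 1_\cS e^{-Y}\dd x=m^{-1}e^{-m^{5/4}\Bsn}$, and
therefore $\int_0^\infty w\dd x=\Psi(s)$. Differentiating \eqref{PI}
gives
\begin{equation}\label{vw}
-v''+2uv=2,\qquad-w''+2uw=2v^2 .
\end{equation}

We need some estimates as $x\to\infty$, with $s$ fixed. Replace $m$ by
$m/x$ in \eqref{u}. Dominated convergence and the first formula in
\eqref{u0} give $u(x;1,1)\sim\sqrt{2x}$. By \eqref{bdd},
$u\sim\sqrt{2x}$ for all $s>s_*$, and $v$ and $w$ are bounded. The
maximum principle, applied to \eqref{vw} on a half-line, now gives
$v=O(x^{-1/2})$ and then $w=O(x^{-3/2})$. The equations bound the second
derivatives, and interpolation over intervals of length $x^{-1/4}$
bounds the first derivatives:
\begin{align*}
u'&=O(x^{3/4}),&v'&=O(x^{-1/4}),&w'&=O(x^{-5/4}),\\
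u''&=O(x),&v''&=O(1),&w''&=O(x^{-1}).
\end{align*}
It follows that
\[
\partial_s^2H=(v')^2-u'w'-v''v+u''w+2v=O(x^{-1/2}).
\]
Differentiating \eqref{FH} twice and letting $X\to\infty$, we get
$F''=\int_0^\infty w\dd x=\Psi$.

Finally, \eqref{vw} gives $(vw'-wv')'=2w-2v^3$. The function $vw'-wv'$
tends to 0 at infinity by the estimates above, and at $0$ by
\eqref{laurent}. Hence $\int w=\int v^3$.
\end{proof}

\begin{lemma}\label{Lexp}
We have $\E\Bsn=3\cdot2^{-3/4}\sqrt\pi/\Gamma(3/4)$. As $g\downarrow0$,
there is an asymptotic expansion
\begin{equation}\label{Fexp}
F(\tfrac12,g)\sim\sum_{k\ge0}\frac{(-g)^k}{k!}\,
\frac{2^{\nu_k}\Gamma(\nu_k)}{\sqrt{2\pi}}\E\Bsn^k
=\frac13+3\sqrt2\,g+\dotsb .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{u},
\[
u(x;s,0)-\sqrt{2s}=\int_0^\infty e^{-sm}\,\P\bigl(m^{1/4}|\Wmin|\ge x\bigr)
\frac{\dd m}{\sqrt{2\pi m^3}} .
\]
We differentiate in $s$, integrate over $x$ and use \eqref{u0}. This
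gives
\[
(2\pi)^{-1/2}\Gamma(3/4)s^{-3/4}\E|\Wmin|=\tfrac34(8s)^{1/4}/s .
\]
Since $\E\Bsn=\E|\Wmin|$, the first claim follows.

For $s>0$ and $g\ge0$, the function $u-6x^{-2}$ is infinitely
differentiable in $(s,g)$, with derivatives bounded uniformly in
$0<x\le2$. By \eqref{FH}, $F$ is infinitely differentiable there too.
Let $F_k(s)$ be its $k$th Taylor coefficient at $g=0$. By \eqref{scale},
$F(s,g)=a^6F(a^{-4}s,a^{-5}g)$, so $F_k(s)=F_k(1)s^{-\nu_k}$. The same
scaling and Lemma~\ref{LF2} give
\[
\partial_s^2F(s,g)=\int_0^\infty e^{-sm}\psi\bigl(gm^{5/4}\bigr)
\frac{\dd m}{\sqrt{2\pi m}} .
\]
Comparing coefficients of $g^k$, we obtain
\[
\nu_k(\nu_k+1)F_k(1)=\frac{(-1)^k}{k!\sqrt{2\pi}}\Gamma(\nu_k+2)\E\Bsn^k .
\]
Since $\nu_k\notin\{0,-1\}$, this proves \eqref{Fexp}.
\end{proof}

\section{The cubic oscillator}\label{Sosc}

At a pole, the linear system associated with the first Painlev\'e
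equation reduces to a cubic oscillator; see Masoero \cite{Mas}. We show
that for our particular solution $u$ the coefficient $F$ is an
eigenvalue. Eigenfunctions of cubic oscillators were classified by their
non-real zeros by Eremenko and Gabrielov \cite{EG}; the one that occurs
here has none.

We recall some classical facts \cite{Hil,Sib}. Let $P$ be a cubic
polynomial with positive leading coefficient, and let $p\not\equiv0$
solve $p''=Pp$. In each of the five sectors
$\Omega_j:=\{|\arg z-2\pi j/5|<\pi/5\}$, $|j|\le2$, the solution either
decays or grows, exponentially in $|z|^{5/2}$ on closed subsectors. It
cannot decay in two adjacent sectors. If it grows in two adjacent
sectors, then it has infinitely many zeros whose arguments tend to that
of their common boundary ray.

\begin{lemma}\label{Lax}
Let $g>0$ and $s>g^{4/5}s_*$. The equation
\begin{equation}\label{cubic}
36g^2p''(z)=\bigl(\tfrac16z^3-sz+F(s,g)\bigr)p(z)
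\end{equation}
has a nonzero solution that decays in $\Omega_1$ and $\Omega_{-1}$, and
thus along every vertical line.
\end{lemma}

\begin{proof}
For $x>0$ and $\lambda\in\bbC$, put $V:=\lambda+u/3$ and
$B:=(u-6\lambda)/g$. Consider the system
\begin{equation}\label{pair}
\phi''=V\phi,\qquad\partial_\lambda\phi=B\phi'-\tfrac12B'\phi ,
\end{equation}
where primes denote derivatives in $x$. By \eqref{PI},
$2B'V+BV'-\frac12B'''=1$. Hence, if a family $\phi$ solves the first
equation, then so does
$\tilde\phi:=\partial_\lambda\phi-B\phi'+\frac12B'\phi$. The system is
therefore compatible. Its solutions form a two-dimensional space and are
entire in $\lambda$.

We claim that some nonzero solution is square integrable at $x=\infty$
for every $\lambda$. Fix $\lambda_0$. Since $u\to\infty$, we can choose
$X$ such that $\Re V\ge1$ on $[X,\infty)$ for $\lambda$ near
$\lambda_0$. The solutions of $\phi''=V\phi$ in $L^2(X,\infty)$ are then
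the multiples of a single one with $\phi(X)=1$. This solution is
analytic in $\lambda$ as an element of $L^2(X,\infty)$, and $\phi$ and
$\phi'$ decay exponentially. Thus $\tilde\phi\in L^2(X,\infty)$, and so
$\tilde\phi$ is a multiple of $\phi$. After multiplying $\phi$ by a
suitable function of $\lambda$, we have $\tilde\phi=0$. Consequently,
the line of solutions of \eqref{pair} that are square integrable at
infinity for a given $\lambda$ is locally constant in $\lambda$. This
proves the claim. Let $\phi$ be such a solution.

At $x=0$ we expand $\phi=\sum_{j\ge0}\phi_j(\lambda)x^{j-1}$. By
\eqref{laurent}, the first equation in \eqref{pair} gives, for $j\le6$,
\[
j(j-3)\phi_j=\lambda\phi_{j-2}+\frac s{15}\phi_{j-4}+\frac g9\phi_{j-5}
-\frac F{126}\phi_{j-6}.
\]
Thus $\phi_1=0$, no logarithmic term occurs, and $\phi$ is determined by
the entire functions $\phi_0$ and $\phi_3$. Further,
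\begin{gather*}
\phi_2=-\frac\lambda2\phi_0,\qquad
\phi_4=\Bigl(\frac s{60}-\frac{\lambda^2}8\Bigr)\phi_0,\\
36\phi_6=-\Bigl(\frac{\lambda^3}4+\frac{s\lambda}{30}+\frac F{63}\Bigr)\phi_0 .
\end{gather*}
The coefficients of $x^{-1}$ and $x^2$ in the second equation give
$g\,\partial_\lambda\phi_0=18\phi_3$ and
\[
g\,\partial_\lambda\phi_3=36\phi_6-18\lambda\phi_4+\frac F{14}\phi_0
=\Bigl(2\lambda^3-\frac{s\lambda}3+\frac F{18}\Bigr)\phi_0 .
\]
Hence $p(z):=\phi_0(z/6)$ solves \eqref{cubic}.

If $\phi_0(\lambda)=0$, then $\phi=O(x^2)$ at $0$, and integration by
parts gives $\int_0^\infty(|\phi'|^2+V|\phi|^2)\dd x=0$. So $\lambda$ is
real. Thus $p$ has only real zeros, and each of the four non-real
boundary rays borders a sector in which $p$ decays. If $p$ decayed in
$\Omega_0$, it would grow in $\Omega_{\pm1}$, and hence decay in the
adjacent sectors $\Omega_2$ and $\Omega_{-2}$. This is impossible. So
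$p$ grows in $\Omega_0$ and decays in $\Omega_{\pm1}$.
\end{proof}

We next use two known results on the operator
\begin{equation}\label{pert}
-\frac{\mathrm d^2}{\mathrm dy^2}+\frac12y^2+\frac{\ii\gamma}6y^3,
\qquad\gamma>0 .
\end{equation}
The first is due to Caliceti, Graffi and Maioli \cite{CGM}. For small
$\gamma$, a fixed small neighbourhood of the unperturbed ground state
$2^{-1/2}$ contains exactly one eigenvalue $E(\gamma)$, and the
Rayleigh--Schr\"odinger series is an asymptotic expansion of
$E(\gamma)$.

The second is the expression of this series by connected Feynman graphs
\cite{BW}, \cite[Section 20]{Sim}. The coefficient of
$(\ii\gamma)^{2k-2}$ is $-\sum_{G\in\cG_k}J(G)/|\Aut G|$, and odd powers
do not occur. Here $J(G)$ is the integral, over the times $t_i\in\bbR$
of all vertices but one, of the product over the edges $ij$ of the
covariance
\[
2^{-1/2}e^{-\sqrt2|t_i-t_j|}
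=\int_0^\infty(2\pi\ell)^{-1/2}e^{-(t_i-t_j)^2/2\ell}\,e^{-\ell}\dd\ell .
\]
For fixed edge lengths, the Gaussian integral over the times equals
$(2\pi)^{-k/2}U_G(\ell)^{-1/2}$, by Kirchhoff's theorem. Hence, with
$A_k$ as in \eqref{Ak},
\begin{equation}\label{RS}
E(\gamma)\sim2^{-1/2}-\sum_{k\ge2}(-\gamma^2)^{k-1}A_k .
\end{equation}

\begin{proof}[Proof of Theorem \ref{Tid} for $d=3$, and of \eqref{double}]
Take $s=1/2$ and $\gamma:=\sqrt{6g}$ in Lemma~\ref{Lax}, and substitute
$z=1+\ii\gamma y$. This shows that $(F(\frac12,g)-\frac13)/(6g)$ is an
eigenvalue of \eqref{pert}. By \eqref{Fexp} it tends to $2^{-1/2}$ as
$g\downarrow0$, so it equals $E(\gamma)$ for small $g$. By \eqref{RS},
\[
F(\tfrac12,g)\sim\frac13+3\sqrt2\,g+\sum_{k\ge2}(-6g)^kA_k .
\]
Comparison with \eqref{Fexp} and \eqref{mom3} gives
$\E\Bsn^k=\E(12\pi I_3)^k$ for $k\ge2$. The first moments agree by
Lemma~\ref{Lexp} and \eqref{mom3}. Since the law of $I_3$ is determined
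by its moments, Theorem~\ref{Tid} follows.

Now take $g=1$ and substitute $z=6^{3/5}\ii y$ in \eqref{cubic}. This
shows that $6^{-4/5}F(s)$ is an eigenvalue of \eqref{osc} with
$\alpha=6^{-1/5}s$. The two substitutions, together with the scaling
\eqref{scale}, identify the eigenvalue problem \eqref{osc} for large
$\alpha$ with \eqref{pert} for small $\gamma$. Under this
identification, $E(\gamma)$ is the eigenvalue called $\cE(\alpha)$ in
Section~\ref{Sintro}. Hence
\begin{equation}\label{FE}
F(s)=6^{4/5}\cE\bigl(6^{-1/5}s\bigr)
\end{equation}
for large $s$, and by analytic continuation for all $s>s_*$. By Landau's
theorem, the Laplace transform $\Psi=F''$ of a positive function is
singular at $s_*$ if $s_*$ is finite. Thus $s_*=6^{1/5}\alpha_*$, and
\eqref{double} follows from Lemma~\ref{LF2}.
\end{proof}

\begin{remark}
The two graphs in $\cG_2$ give $A_2=11/144$, and hence
$\E\Bsn^2=\frac{11}4\sqrt{2\pi}$. This value can be checked without the
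oscillator. Invariance under re-rooting gives
$\E\Wmin^2=\E\Bsn^2+\E(\int W)^2$. Here $\E\Wmin^2=3\sqrt{2\pi}$ by
\eqref{u0}, and $\E(\int W)^2=\frac14\sqrt{2\pi}$ by \eqref{crt}.
\end{remark}

\section{Asymptotics of the Laplace transform}\label{Sasym}

Throughout this section $g=1$.

\begin{lemma}\label{Lfin}
The abscissa $s_*$ is finite, and $F(s)$ has a finite limit $F_*$ as
$s\downarrow s_*$.
\end{lemma}

\begin{proof}
Let $s_*<s\le1$; the constants below do not depend on $s$. Choose a
smooth $\zeta\ge0$ with compact support in $(0,2)$ that equals 1 near
$x=1$. By \eqref{PI},
\[
\int\zeta^4(u^2-2s-2x)\dd x=\int(\zeta^4)''u\dd x
\le\frac12\int\zeta^4u^2\dd x+C .
\]
Hence $s\ge-C$, so $s_*$ is finite. Moreover $\int\zeta^4u^2\le C$.
Therefore $u$ and $u''$ are bounded in $L^1$ near $x=1$, and so $u(1)$,
$u'(1)$ and $H(1)$ are bounded. Since $u''\ge-4$ on $(0,1]$, we also get
$u\ge-C$ there.

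Let $y:=6x^{-2}-u$. Then $y(0+)=0$ and
\[
y''=(6x^{-2}+u)y+2(s+x).
\]
On a fixed interval $(0,x_1]$ we have $6x^{-2}+u\ge1$, so $y\le2|s|$ at
any positive local maximum in this interval. On $[x_1,1]$ we have
$y\le C$. Thus $y\le C$ on $(0,1]$, and $F(s)\le C$ by \eqref{FH}. Since
$F$ is convex by Lemma~\ref{LF2}, it has a finite limit at $s_*$.
\end{proof}

The last step in the next proof is in the spirit of the argument of
Crandall and Rabinowitz \cite{CR} for turning points of convex problems.

\begin{lemma}\label{Lsqrt}
Near $s_*$, $F$ is an analytic function of $\sqrt{s-s_*}$ with a nonzero
linear term.
\end{lemma}

\begin{proof}
Write \eqref{cubic} as $p''=Pp$, and regard $s$ and $F$ as independent
complex parameters. There are solutions $p_\pm$ that decay in
$\Omega_{\pm1}$ and are entire in the parameters \cite{Sib}. Their
Wronskian $\mathcal W(s,F)$ is entire. By Lemma~\ref{Lax} it vanishes at
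$(s,F(s))$ for $s>s_*$, and hence at $(s_*,F_*)$.

We first show that the gradient of $\mathcal W$ is nonzero at this
point. (The smoothness of such spectral curves is known, see \cite{EG}.)
There, $p_+$ and $p_-$ are multiples of one solution $p$. Let
$m_j:=\int_{\ii\bbR}z^jp(z)^2\dd z$. By Green's formula,
$\partial_F\mathcal W$ and $\partial_s\mathcal W$ are nonzero multiples
of $m_0$ and $m_1$, respectively. We have
$(p^2)'''=4P(p^2)'+2P'p^2$. Multiplying by $z^j$ and integrating by
parts expresses $m_{j+2}$ as a linear combination of lower moments, for
every $j\ge0$. If $m_0=m_1=0$, then all moments of $p^2$ vanish. This is
impossible, because $p^2$ decays faster than exponentially on $\ii\bbR$.

If $\partial_F\mathcal W\ne0$, then $F(s)$ is analytic at $s_*$, which
contradicts Landau's theorem. So $\partial_F\mathcal W=0$ and
$\partial_s\mathcal W\ne0$. Near $(s_*,F_*)$ the zero set is thus the
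graph of an analytic function $s=\sigma(F)$, and $\sigma-s_*$ vanishes
at $F_*$ to some finite order $k\ge2$. As $s\downarrow s_*$, we have
$|F'(s)|\to\infty$ and
\begin{equation}\label{ratio}
\frac{F''(s)}{|F'(s)|^3}=|\sigma''(F(s))|\to|\sigma''(F_*)| .
\end{equation}

On the other hand, differentiate the convergent series \eqref{laurent}
in $s$. Since $s$ and $F(s)$ stay bounded, we get, uniformly for small
$x$,
\[
v(x)=O(x^2)-\tfrac1{42}F'(s)\,x^4\bigl(1+O(x)\bigr).
\]
Recall that $v\ge0$. It follows that $v\ge c|F'(s)|$ on a fixed interval
when $s$ is close to $s_*$. By Lemma~\ref{LF2},
$F''(s)\ge c|F'(s)|^3$. Now \eqref{ratio} gives $\sigma''(F_*)\ne0$,
that is, $k=2$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{Tsn}]
By Lemma~\ref{Lsqrt} and \eqref{FE}, $\cE$ has a square root singularity
at $\alpha_*$. Moreover, $\Psi=F''$ extends to a disc around $s_*$, slit
to the left of $s_*$, and there
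\begin{equation}\label{sing}
\Psi(s)\sim c_0(s-s_*)^{-3/2},\qquad s\to s_*,
\end{equation}
for some $c_0>0$.

Let $f(m):=\psi(m^{5/4})/\sqrt{2\pi m}$. This function is analytic for
$|\arg m|<2\pi/5$. Since $|\psi(t)|\le\psi(\Re t)$,
\[
|f(me^{\ii\vartheta})|\le f\bigl(m\cos^{4/5}(5\vartheta/4)\bigr),\qquad m>0 .
\]
Rotating the ray of integration by a small angle $\vartheta$ therefore
continues $\Psi$ to the half-plane
$\Re((s-s_*)e^{\ii\vartheta})>C\vartheta^2$. If $\vartheta>0$ is small
enough, the half-planes for $\pm\vartheta$ and the slit disc together
cover the sector $|\arg(s-s_*)|\le(\pi+\vartheta)/2$, $s\ne s_*$. By
dominated convergence, $\Psi\to0$ uniformly at infinity in this sector.

In the inversion formula $f(m)=(2\pi\ii)^{-1}\int e^{sm}\Psi(s)\dd s$,
we may thus move the contour to the boundary of the sector, passing to
the right of $s_*$ at distance $1/m$. Then \eqref{sing} and Hankel's
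formula give
\[
f(m)\sim\frac{c_0}{\Gamma(3/2)}m^{1/2}e^{s_*m},\qquad m\to\infty .
\]
Since $\psi\le1$, we must have $s_*<0$. This proves \eqref{psias}.
\end{proof}

\section{Proof of Theorem \ref{Tcomp}}\label{Sproof}

If $n\le D^{1/4}$, then $\beta\to0$, and $S$ is injective with
probability at least $1-n^2/D$. We may therefore assume that
$n\to\infty$. Put
\[
N:=n^{1/10000},\qquad\eps:=N^{-16},\qquad\delta_0:=1/20000 .
\]
For large $n$ we have $\beta\le N$, and thus $D\ge n^{5/4}/N$.

By Jensen's inequality, $\E e^{-\beta I_d}\ge e^{-CN}$. Additive errors
$O(e^{-N^2/2})$ can thus be ignored, and we call an event
\emph{negligible} if its probability is $O(n^Ce^{-N^2})$. We write
$X\approx X'$ if $X=(1+o(1))X'+O(e^{-N^2/2})$. All estimates are uniform
in $n\le n_0^{1+\delta_0}$.

For a measure $\nu$ of mass at most 1, let
$\Lambda(\nu):=\beta I^\eps(\nu)$. Since $p_\eps\le N^{24}$ and
$|\nabla p_\eps|\le CN^{32}$, this functional has the following two
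properties.
\begin{itemize}
\item[(a)] $\Lambda\le N^{25}$, and removing a mass $a$ from $\nu$
changes $\Lambda$ by at most $N^{25}a$.
\item[(b)] Moving each point of $\nu$ by at most $a$ changes $\Lambda$
by at most $CN^{33}a$.
\end{itemize}
Write $\Lambda_n:=\Lambda(\mun)$. The theorem follows from the next two
lemmas.

\begin{lemma}\label{L1}
$\E e^{-\Lambda_n}\approx\E e^{-\beta I_d}$.
\end{lemma}

\begin{proof}
By \eqref{Ik} with $k=\lceil N^2\rceil$ and Markov's inequality, we have
$0\le\beta I_d-\Lambda(\mu)\le C/N$ outside a negligible event.

Let $r:=\lceil N^{55}\rceil$. Replace each of $\mu$ and $\mun$ by the
empirical measure of $r$ independent samples from it. By (a), this
changes the conditional mean of $\Lambda$ by $O(N^{25}/r)$. By the
bounded differences inequality, the deviation from that mean exceeds
$1/N$ with probability at most $2\exp(-cr/N^{52})$, which is negligible.
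So it is enough to compare the two samples.

Let $J:=\lceil n^{1/4}\rceil$. To a spanned subtree we assign a
\emph{box}, consisting of its shape and the integers
$k_e=\lfloor\ell_e/J\rfloor$ in the discrete case, or
$k_e=\lfloor\sqrt n\,\ell_e/J\rfloor$ in the continuous case. Call the
box \emph{good} if $y:=Jn^{-1/2}\sum_ek_e$ lies in $[1,r^2]$.

Let $Z$ be the total length, divided by $\sqrt n$ in the discrete case.
Summing \eqref{q}, or integrating \eqref{crt}, gives in both cases
\[
\E e^Z\le(Cr)^r,\qquad\P(Z\le2)\le\frac{(Cr)^r}{(2r-3)!} .
\]
(For the first bound, use $q(s)\le Cn^{3/2-r}e^{-2|\ell|/\sqrt n}$.)
Hence the box is good outside a negligible event.

Note that $r^3J/\sqrt n$, $r^6/\sqrt n$ and $r/J$ all tend to 0. On a
good box, the density \eqref{crt} therefore equals
$(1+o(1))ye^{-y^2/2}$, and $q(s)=(1+o(1))n^{3/2-r}ye^{-y^2/2}$. The box
contains $J^{2r-3}$ integer vectors, and at least $(J-1)^{2r-3}$ of them
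have all entries positive. Consequently, the probabilities of a good box
in the two models have ratio $1+o(1)$, uniformly over the good boxes.

Now fix two subtrees, one of each kind, in the same good box. We couple
the increments along each edge, one coordinate at a time. A coordinate
of a step is obtained by rounding a uniform variable on $[-M/2,M/2]$,
which has variance $M^2/12$. Measure displacements in units of
$M/\sqrt{12}$. There are three errors.
\begin{itemize}
\item The rounding errors are independent, centred and bounded by $C/M$,
and $M\ge n^{2/5}$. Hoeffding's inequality applies to their sum.
\item By Koml\'os, Major and Tusn\'ady \cite{KMT}, the sum of at most
$n$ standardized uniform variables can be coupled to a Brownian motion
so that the error exceeds $C\ln n+t$ with probability at most
$Ce^{-ct}$.
\item The two lengths of the edge differ by at most $J$. This
contributes a centred normal variable of variance at most $J$.
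\end{itemize}
Outside a negligible event, all these errors are at most $n^{1/5}$.
After a translation, the two rescaled samples then differ by at most
$Crn^{-1/20}$ at every point. By (b), the two values of $\Lambda$ differ
by $o(1)$. Summing over the good boxes proves the lemma.
\end{proof}

\begin{lemma}\label{L2}
$\P(S\text{ is injective})\approx\E e^{-\Lambda_n}$.
\end{lemma}

\begin{proof}
Let $b:=\lceil Mn^{-1/20}\rceil$. Then $nb^{-d}\le n^{-1/20}$ for large
$n$. Partition $\bbZ^d$ into cubic \emph{cells} of side $b$. We take
$S_1$ uniform on one cell and independent of $T$ and the steps; this
affects neither injectivity nor $\Lambda_n$. Given $T$, the map $S$ is
then uniform among all maps with $S_1$ in that cell and all steps of
$\|\cdot\|_\infty$-norm at most $L$.

Call a vertex \emph{free} if every point of its cell is within distance
$L$ of every point in the cells of its neighbours in $T$. Let $V^*$ be
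the set of endpoints of steps of norm greater than $L-2b$. Every vertex
outside $V^*$ is free. By the Chernoff bound,
\begin{equation}\label{Vstar}
|V^*|\le Cn^{19/20}
\end{equation}
outside a negligible event.

Condition on $T$, on the cells of all vertices, and on the positions of
the vertices that are not free. The free vertices are then independent
and uniform on their cells. Suppose that a cell $Q$ contains $n_Q$
vertices, of which $f_Q$ are free. The conditional probability that $S$
is injective equals
\begin{equation}\label{Pi}
\mathbf 1\{\text{the non-free vertices have distinct positions}\}
\prod_Q\prod_{j=n_Q-f_Q}^{n_Q-1}\bigl(1-jb^{-d}\bigr).
\end{equation}

\emph{The upper bound.}
The expression \eqref{Pi} is at most
$\exp(nb^{-d}-\frac12b^{-d}\sum_Qf_Q^2)$. Spread the mass $1/n$ of each
free vertex uniformly over the cube of side $hb$ that corresponds to its
cell, and let $\rho$ be the resulting density on $\bbR^d$. By (a), (b)
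and \eqref{Vstar},
\[
\frac12b^{-d}\sum_Qf_Q^2=\frac\beta2\int\rho^2
\ge\Lambda(\rho\dd x)\ge\Lambda_n-o(1)
\]
outside a negligible event. This proves the upper bound.

\emph{A bound on high frequencies.}
For $a\in\{b,8L\}$ and $z\in\bbZ^d$, let
\[
\rho_a(z):=a^{-d}\#\{i:S_i\in z+[0,a)^d\}.
\]
Let $\chi_a$ be the characteristic function of the uniform distribution
on $\{0,\dots,a-1\}^d$, and put
\[
R_a:=\frac\beta{(2\pi)^d}\int_{\|h\xi\|_\infty\le\pi}
|\hmun(\xi)|^2|\chi_a(h\xi)|^2\bigl(1-e^{-\eps|\xi|^2/2}\bigr)\dd\xi .
\]
By Parseval's identity,
\begin{equation}\label{par}
\frac12\sum_z\rho_a(z)^2\le\Lambda_n+R_a .
\end{equation}
Lemma~\ref{LF} gives
$\|R_a\|_k\le Ck(\beta\eps^{1/4}+na^{-d})\le CkN^{-3}$. Taking
$k=\lceil N^2\rceil$, we see that $R_a\le C/N$ outside a negligible
event.

\emph{The lower bound.}
Let $\mathcal D$ be the event that the vertices of $V^*$ have distinct
positions. It does not depend on $S_1$. The expression \eqref{Pi} is at
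least
\[
\mathbf 1_{\mathcal D}\exp\Bigl(-\frac{1+2nb^{-d}}{2b^d}\sum_Qn_Q^2\Bigr).
\]
The average of $b^{-d}\sum_Qn_Q^2$ over $S_1$ is $\sum_z\rho_b(z)^2$. By
Jensen's inequality, \eqref{par} and (a),
\[
\P(S\text{ is injective})\ge
(1-o(1))\E\bigl(e^{-\Lambda_n};\mathcal D\bigr)-O\bigl(e^{-N^2/2}\bigr).
\]

It remains to remove $\mathcal D$. Condition on $T$, fix two vertices
$i\ne j$, and consider the last step on the path from $i$ to $j$. By
(b), changing this step changes $\Lambda_n$ by $o(1)$. Given all other
steps, at most one of its $D$ values gives $S_i=S_j$. If there is such a
value, then $\|S_i-S_j\|_\infty\le2L$ for all values. The step does not
affect the event $\{i\in V^*\}$ unless $i$ and $j$ are adjacent. Summing
over $i$ and $j$, we obtain
\begin{equation}\label{Dc}
\E\bigl(e^{-\Lambda_n};\mathcal D^c\bigr)
\le\frac2D\E\bigl(e^{-\Lambda_n}(2n+N^*)\bigr),
\end{equation}
where $N^*$ is the number of pairs $(i,j)$ with $i\in V^*$ and
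$\|S_i-S_j\|_\infty\le2L$.

Take $a=8L$, and define $\rho^*\le\rho_a$ in the same way as $\rho_a$,
counting only the vertices of $V^*$. Then
$N^*/D\le C\sum_z\rho^*(z)\rho_a(z)$. Split $\rho_a=\rho'+\rho''$ by the
Fourier multipliers $e^{-\eps|\xi|^2/2}$ and $1-e^{-\eps|\xi|^2/2}$. We
have $|\rho'|\le N^{25}/n$ and $\sum_z\rho''(z)^2\le R_a$. Wherever
$\rho_a>2N^{25}/n$, we have $\rho_a\le2\rho''$. Hence
\[
\sum_z\rho^*(z)\rho_a(z)\le\frac{2N^{25}}n|V^*|+4R_a ,
\]
which is $o(1)$ outside a negligible event. Since $n/D\to0$ and always
$N^*\le n^2$, the right side of \eqref{Dc} is
$o(1)\E e^{-\Lambda_n}+O(e^{-N^2/2})$. This proves the lower bound.
\end{proof}

\end{document}
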